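\documentclass{amsart}

\usepackage{amssymb, amsmath}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ZZ}[1]{{\Z/{#1}\Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mc}{\mathcal}
\newcommand{\rs}{\upharpoonright}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\setcounter{section}{-1}

\title{Mixing Abelian actions with arbitrary spectral multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any non-compact locally compact second countable Abelian group. We prove that every non-empty subset of $\N\cup\{\infty\}$ is the set of spectral multiplicities of a free mixing probability preserving $G$-action, and also of a free rigid weakly mixing one. For $G=\Z$ this solves the spectral multiplicity problem for ergodic transformations.
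\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper, $G$ is an Abelian group which is locally compact, second countable and non-compact, and $\N=\{1,2,\dots\}$. A measure preserving $G$-action $T$ on a standard probability space $(X,\mu)$ gives rise to the Koopman representation
$$
U_T(g)f:=f\circ T_g
$$
in the space $L^2_0(X)$ of square integrable functions with zero integral. We write $\mc M(T)\subset\N\cup\{\infty\}$ for the set of essential values of its spectral multiplicity function. Our subject is the \emph{spectral multiplicity problem}:
\begin{enumerate}
\item[({\bf Pr})]
{\it which sets $E\subset\N\cup\{\infty\}$ are equal to $\mc M(T)$ for some free ergodic $G$-action $T$?}
\end{enumerate}

Most of the earlier work concerns $G=\Z$. Kwiatkowski and Lema\'nczyk \cite{KwL}, continuing \cite{Os}, \cite{Ro} and \cite{GKLL}, realized all sets containing $1$. The case $E=\{N\}$ is Rokhlin's problem on homogeneous spectrum. It was settled in \cite{Ry1} and \cite{A1} for $N=2$ and by Ageev \cite{A2} in general. Further realizable sets are $N\cdot E$ with $1\in E$ \cite{D1}, all sets containing $2$ (\cite{KaL}, \cite{D2}), and some special families such as $\{n,m,nm\}$ \cite{Ry3}. Mixing realizations are known for the sets containing $1$ or $2$ \cite{D3}, for singletons \cite{T2} and for some special families. It has long been expected that there is no restriction on $E$ (see the surveys \cite{D4} and \cite{KnL}), and for transformations preserving an infinite measure this was proved in \cite{DR}. In the probability preserving case we know of no earlier realization even of $\{3,4\}$ or $\{3,5\}$.

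Less is known for other groups. Danilenko and Solomko \cite{DS} found weakly mixing realizations of every $\{N\}$ for a large class of groups $G$. Their theorem leaves out the case where $G$ is a non-split extension of a discrete group of bounded exponent by a compact group. The sets containing $1$ or $2$ were then realized for $\R$ and some other groups in \cite{DL}, and the families from \cite{Ry3} for $\R^d$ and discrete groups in \cite{So}.

We answer (Pr) for all $G$ and all $E$. Recall that $T$ is \emph{mixing} if $U_T(g)\to0$ weakly as $g\to\infty$, and \emph{rigid} if $U_T(g_n)\to I$ for some sequence $g_n\to\infty$.

\begin{Th}\label{MainTh}
Let $G$ be a non-compact locally compact second countable Abelian group and let $E$ be a non-empty subset of $\N\cup\{\infty\}$. Then
\begin{enumerate}
\item[(i)] there is a free rigid weakly mixing probability preserving $G$-action $T$ with $\mc M(T)=E$;
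\item[(ii)] there is a free mixing probability preserving $G$-action $T$ with $\mc M(T)=E$.
\end{enumerate}
\end{Th}

Taking $E=\{N\}$, we obtain the main theorem of \cite{DS} with no structural assumption on $G$ and with mixing in place of weak mixing. Compact groups have to be excluded, since their ergodic actions have simple spectrum.

The proof combines two known mechanisms. The first is Ageev's method of generic actions of an auxiliary non-Abelian group \cite{A2}, in the form given in \cite{D1} and \cite{DS}. It supplies a base action with homogeneous spectrum of multiplicity $N=\min E$. The second comes from \cite{GKLL} and \cite{KwL}. It supplies a compact Abelian extension whose Fourier components fall into unitary equivalence classes of prescribed sizes. When the two were combined in \cite{D1}, each component inherited the multiplicity of the base, which led to the sets $N\cdot E$. Our main point is that the components can have \emph{simple} spectrum for any $N$. For $N=2$ this effect was obtained in \cite{KaL} and \cite{D2} from the product structure of a Cartesian square. We obtain it by choosing generically, and at the same time, an action of the auxiliary group and a cocycle which is defined only on the subgroup $G$. Simplicity can then be tested on one example in which $G$ acts non-ergodically and the cocycle separates the spectra of the ergodic components.

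Sections~\ref{AlgSec} and~\ref{PairSec} are preparatory. Part (i) is proved in Section~\ref{WMSec} and part (ii) in Section~\ref{MixSec}. For (ii) we use a version of the leash topology of Alpern \cite{Al} and Tikhonov \cite{T1}. The strategy of reaching mixing through systems whose failure to mix is small is taken from Ryzhikov \cite{Ry2} and Tikhonov \cite{T1}, \cite{T2}. We carry it out by a product construction which works for every $G$.

\section{Algebraic realization of the multiplicities}\label{AlgSec}

In this section we choose a ring of coefficients adapted to $G$ and encode $E$ by a subgroup of a group ring. Given a ring $C$, let $C^{(\N)}$ be the direct sum of countably many copies of its additive group.

\begin{Lem}\label{Ring}
There is a ring $C$, equal to $\Z$ or to $\ZZ p$ with $p$ prime, with the following property. For every countable subgroup $\Sigma\subset\widehat G$, some subgroup of $\widehat G$ isomorphic to $C^{(\N)}$ meets $\Sigma$ trivially.
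\end{Lem}

\begin{proof}
The locally compact group $\widehat G$ is not discrete, so it is uncountable. If $\{\omega\in\widehat G\mid\omega^p=1\}$ is uncountable for some prime $p$, put $C:=\ZZ p$. In this vector space over $C$, every countable subspace has an infinite dimensional complement, and the claim follows.

Otherwise, induction on the number of prime factors of $n$ shows that all the maps $\omega\mapsto\omega^n$, $n\in\N$, have countable kernels. Hence, for a countable subgroup $\Sigma'$, only countably many $\omega$ satisfy $\omega^n\in\Sigma'$ for some $n\in\N$. We can therefore choose $\omega_1,\omega_2,\dots$ so that no positive power of $\omega_k$ lies in $\langle\Sigma,\omega_1,\dots,\omega_{k-1}\rangle$. Thus $C:=\Z$ has the property.
\end{proof}

Fix such a ring $C$. Let $J$ be the group $C^{(\N)}$ written multiplicatively, and let $M:=C[J]$ be its group ring. The elements of $M$ are finite sums $m=\sum_j m(j)j$, and $J$ acts on $M$ by multiplication. For an additive subgroup $H\subset M$ we put
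$$
\ell_H(m):=\#(Jm\cap H).
$$
The next lemma plays the role of the algebraic lemma of \cite{KwL} (see also \cite{D2}), which deals with the orbits of a single automorphism. We need a version that is valid in every characteristic.

\begin{Lem}\label{Alg}
For each non-empty $E\subset\N\cup\{\infty\}$, there is an additive subgroup $H\subset M$ such that $\{\ell_H(m)\mid 0\ne m\in H\}=E$.
\end{Lem}

\begin{proof}
Let $\Bbbk$ be the field of fractions of $C$. For a linear subspace $L\subset\Bbbk[J]$, define $\ell_L$ by the same formula. This function is constant on each \emph{class} $[m]:=\Bbbk^\times Jm$, $m\neq0$. It suffices to find $L$ with $\ell_L(L\setminus\{0\})=E$, because then $H:=L\cap M$ is as required. Note that
\begin{equation}\label{Eig}
\text{if $0\ne u\in\Bbbk[J]$, $j\in J$, $c\in\Bbbk$ and $ju=cu$, then $c=1$.}
\end{equation}
Indeed, in characteristic $0$ the element $j$ preserves the finite set $\supp u$, so $j=1$. In characteristic $p$ we have $j^p=1$, so $c=c^p=1$.

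Denote the standard generators of $J$ by $s_1,s_2,\dots,t_1,t_2,\dots$. For $n\ge0$, let $J_n$ be generated by $t_1,\dots,t_n$ and all the $s_i$.

\emph{Initial subspace.} Let $L_0:=\{\sum c_is_i\mid\sum c_i=0\}$. We claim that $\ell_{L_0}=1$ on $L_0\setminus\{0\}$. Suppose that $m,jm\in L_0\setminus\{0\}$ and $j\ne1$. For every $s_i\in\supp m$ we have $j=s_{i'}s_i^{-1}$ with some $i'\ne i$. If $C\ne\ZZ2$, then $j$ determines $i$, which is impossible because $\#\supp m\ge2$. If $C=\ZZ2$, then $j$ determines $\{i,i'\}$, so $m=s_i+s_{i'}=jm$. This proves the claim.

\emph{Enlargement.} Let $L\subset\Bbbk[J_n]$ and $0\ne u\in L$. Put $t:=t_{n+1}$ and $L':=L+\Bbbk tu$. We claim that
\begin{enumerate}
\item[(a)] $\ell_{L'}=\ell_L+1$ on $[u]$, and $\ell_{L'}=\ell_L$ on all other classes that meet $L$;
\item[(b)] $\ell_{L'}(h+ctu)\le\ell_L(h)$ whenever $0\ne h\in L$ and $0\ne c\in\Bbbk$.
\end{enumerate}
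If $0\ne m\in L$, then each $jm$ is supported in one coset of $J_n$. So it lies in $L'$ only if it lies in $L$ or in $\Bbbk tu$. The set $Jm\cap\Bbbk tu$ is non-empty exactly when $m\in[u]$, and then it is a singleton by \eqref{Eig}. This gives (a).

Now let $m=h+ctu$ be as in (b) and let $jm\in L'$. Then $j$ either fixes or interchanges the cosets $J_n$ and $tJ_n$. In the first case $jh\in L$ and $ju\in\Bbbk u$, so $jm=jh+ctu$ by \eqref{Eig}. In the second case $C=\ZZ2$ and $j=j't$, where $j'\in J_n$ and $j'h=u$. Then also $j'u=h$, so $jm=m$. Thus $Jm\cap L'\subset(Jh\cap L)+ctu$, which gives (b).

\emph{Induction.} We construct subspaces $L_0\subset L_1\subset\cdots$ with $L_n\subset\Bbbk[J_n]$. When a class first meets one of them, it receives a permanent \emph{target} from $E$. We maintain the condition that $\ell_{L_n}$ never exceeds the target.

Infinitely many classes meet $L_0$, because the supports of its elements can be arbitrarily large. Give these classes targets so that every element of $E$ is used. List all the classes in a sequence in which each appears infinitely often. Suppose that $L_n$ has been defined. If the $(n+1)$-th class contains some $u\in L_n$ and $\ell_{L_n}(u)$ is less than its target, put $L_{n+1}:=L_n+\Bbbk t_{n+1}u$. Every class that meets $L_{n+1}$ but not $L_n$ contains an element $h+ct_{n+1}u$ as in (b). Choose one, and give the class the target of $[h]$. In all other cases put $L_{n+1}:=L_n$. By (a) and (b), the condition is preserved.

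Finally, let $L:=\bigcup_nL_n$. On every class that meets $L$, the function $\ell_L=\sup_n\ell_{L_n}$ is equal to the target. Hence $\ell_L(L\setminus\{0\})=E$.
\end{proof}

\section{Actions of the auxiliary group and their cocycles}\label{PairSec}

In this section we introduce the Polish space in which the category argument takes place, and show that certain equivalence classes are dense in it.

Fix $N\in\N$. Let $B:=J^{\ZZ N}$, let $A$ be the cyclic shift of coordinates in $B$, and let $\langle a\rangle$ be a cyclic group of order $N$. We set
$$
\Gamma:=G\times J\times(B\rtimes\langle a\rangle),\qquad aba^{-1}=Ab\quad(b\in B).
$$
This is the group used in \cite{DS} with an additional central factor $J$. From now on, $J\subset\Gamma$ always means this central factor. We shall also use the subgroups
$$
\Lambda:=G\times\langle a\rangle,\qquad B_i:=\{(A^ib)b^{-1}\mid b\in B\},\quad 0<i<N.
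$$
Each $B_i$ is infinite. The group $\Gamma$ is amenable and unimodular, since it has an open Abelian subgroup of finite index.

All probability spaces on which groups act are standard and non-atomic. An \emph{action} is a continuous homomorphism into $\Aut(X,\mu)$ with the weak topology. We use the following standard facts (see \cite[Chapter~2 and Appendix~B]{Zi}). Every action can be realized as a continuous action on a compact metric space. Every cocycle has a Borel version that satisfies the cocycle identity everywhere. A faithful ergodic action of an Abelian group is free, because the stabilizer is constant along orbits. The orbits of a free action of a non-compact group have measure zero.

Let $D:=\T$ if $C=\Z$, and let $D\subset\T$ be the group of $p$-th roots of unity if $C=\ZZ p$. Thus $z^c$ is defined for $z\in D$ and $c\in C$. A \emph{pair} $P=(T,\phi)$ on $(X,\mu)$ consists of an action $T$ of $\Gamma$ and a $D$-valued cocycle $\phi$ of $T\rs G$. The latter is a family of measurable functions $\phi_g\colon X\to D$, $g\in G$, which is $L^2$-continuous in $g$ and satisfies
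$$
\phi_{g+h}=\phi_g\cdot\phi_h\circ T_g.
$$
We impose no relation between $\phi$ and the rest of $\Gamma$. The pair is \emph{free} if $T$ is free.

For a measurable $b\colon X\to D$, put $(\partial b)_g:=b\circ T_g/b$. For an isomorphism $\theta$ of $X$ onto a probability space, put $\theta P:=(\theta T\theta^{-1},\phi\circ\theta^{-1})$. The pairs $\theta(T,\phi\,\partial b)$ are called \emph{equivalent} to $P$.

Fix $(X,\mu)$ and let $\mc P$ be the set of all pairs on it. It is a closed subset of $C(\Gamma,\Aut(X,\mu))\times C(G,L^2(X))$, where both factors carry the compact-open topology. Hence it is Polish. Suppose we are given $P=(T,\phi)\in\mc P$, a compact set $Q\subset\Gamma$ and a finite set $F\subset L^2(X)$. For a pair $P'=(T',\phi')$ on a space $Y$ and a measure preserving map $\kappa\colon Y\to X$, let
\begin{equation}\label{Delta}
\Delta(P',\kappa):=\max\Bigl\{\sup_{\gamma\in Q,\,f\in F}\|f\circ\kappa\circ T'_\gamma-f\circ T_\gamma\circ\kappa\|,\ \sup_{g\in Q\cap G}\|\phi'_g-\phi_g\circ\kappa\|\Bigr\}.
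\end{equation}
Here and below, norms of functions are $L^2$-norms. As $Q$, $F$ and $\delta>0$ vary, the sets $\{P'\in\mc P\mid\Delta(P',\id)<\delta\}$ form a base of open neighborhoods of $P$.

\begin{Lem}\label{Iso}
For each measure preserving $\kappa\colon Y\to X$, there are isomorphisms $\theta_l\colon Y\to X$ such that $\|f\circ\theta_l-f\circ\kappa\|\to0$ for all $f\in L^2(X)$. They satisfy $\Delta(\theta_lP',\id)\to\Delta(P',\kappa)$ for all $P,Q,F,P'$ as above.
\end{Lem}

\begin{proof}
Take an increasing generating sequence $(\xi_l)$ of finite partitions of $X$. Choose $\theta_l$ so that each atom of $\xi_l$ has the same preimage under $\theta_l$ and under $\kappa$. Then
$$
\|f\circ\theta_l-f\circ\kappa\|\le2\|f-\mathbb E(f\mid\xi_l)\|\to0
$$
uniformly on compact subsets of $L^2(X)$. The functions $f\circ T_\gamma$ and $\phi_g$ in \eqref{Delta} form a compact set, and $\Delta(\theta_lP',\id)=\Delta(P',\theta_l)$. The second claim follows.
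\end{proof}

The following form of the Rokhlin lemma needs neither ergodicity nor tilings.

\begin{Lem}\label{Rokhlin}
Let $K$ be $G$ or $\Gamma$, and let $S$ be a free $K$-action on $(Y,\nu)$. There are Borel maps $\beta_k\colon Y\to K$ and uniformly distributed Borel maps $w_k\colon Y\to[0,1)$ such that
$$
\nu\{y\mid\beta_k(S_\gamma y)=\gamma\beta_k(y)\text{ and }w_k(S_\gamma y)=w_k(y)\}\to1\quad\text{as }k\to\infty,
$$
uniformly for $\gamma$ in compact subsets of $K$.
\end{Lem}

\begin{proof}
We use the following facts on free actions of amenable unimodular groups \cite[Theorem~4.2 and Proposition~4.3]{KPV}. There is a Borel cross section $Y_0\subset Y$ which meets almost every orbit in a non-empty countable set. The orbit relation on $Y_0$ has an invariant probability measure whose null sets have $\nu$-null saturation, and it is amenable with respect to this measure. By \cite{CFW}, an amenable countable relation is hyperfinite off a null set.

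Thus, after removing an invariant null set, we may assume that all stabilizers are trivial, that $Y_0$ meets all orbits, and that the orbit relation on $Y_0$ is an increasing union of finite Borel equivalence relations $\mc O_k$. The Lusin--Novikov theorem gives a Borel map $\rho\colon Y\to Y_0$ which keeps each point in its orbit. Let $\rho_k(y)$ be the least point of the $\mc O_k$-class of $\rho(y)$ in a fixed Borel linear order. Define $\beta_k$ by $y=S_{\beta_k(y)}\rho_k(y)$. Since orbits are null, the distribution of $\rho_k$ has no atoms. So some Borel function $w_k$ of $\rho_k$ is uniformly distributed on $[0,1)$.

Both required equalities hold when $\rho_k(S_\gamma y)=\rho_k(y)$. The Borel functions $\epsilon_k(\gamma):=\nu\{\rho_k\circ S_\gamma\ne\rho_k\}$ tend to $0$ pointwise and satisfy $\epsilon_k(\gamma)\le\epsilon_k(\gamma\gamma')+\epsilon_k(\gamma')$. Integrate this inequality, with respect to Haar measure, over $\gamma'$ in a compact neighborhood $O$ of the identity. For each compact $Q\subset K$ we get
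$$
|O|\sup_{Q}\epsilon_k\le\int_{QO}\epsilon_k+\int_O\epsilon_k\to0.\qedhere
$$
\end{proof}

Let $(S,\psi)$ be a free pair. Apply the lemma to $S\rs G$ and put $b_k(y):=\psi_{-\beta_k(y)}(y)$. By the cocycle identity, $\psi_g(y)b_k(S_gy)=b_k(y)$ whenever $\beta_k(S_gy)=g+\beta_k(y)$. Hence
\begin{equation}\label{Cob}
\|(\psi\,\partial b_k)_g-1\|\to0\quad\text{uniformly on compact subsets of }G.
\end{equation}

For actions without cocycles, the next lemma is known when the group is discrete \cite{FW} and in the setting of \cite[Lemma~2.4]{DS}.

\begin{Lem}\label{Dense}
For every free pair $(S,\psi)$, the pairs on $X$ equivalent to it are dense in $\mc P$.
\end{Lem}

\begin{proof}
We may assume that $(S,\psi)\in\mc P$. Let $\mc C$ be the closure of its equivalence class. The maps $P\mapsto\theta P$ and $(T,\phi)\mapsto(T,\phi\,\partial b)$ are homeomorphisms of $\mc P$, so $\mc C$ is a union of equivalence classes. By \eqref{Cob}, $(S,1)\in\mc C$.

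We show next that $(T,1)\in\mc C$ for every action $T$. Assume that $X$ is compact, with metric $d$, and that $T$ is continuous. Take $\beta_k,w_k$ from Lemma~\ref{Rokhlin} for the $\Gamma$-action $S$. Let $\eta\colon[0,1)\to X$ be a Borel map sending Lebesgue measure to $\mu$, and put
$$
\pi_{k,l}(y):=T_{\beta_k(y)}\,\eta(lw_k(y)\bmod1),\qquad y\in X,\ l\in\N.
$$
The distribution of $w_k$ on any measurable set $X'$ is absolutely continuous. Fej\'er's lemma on periodic functions therefore gives
$$
\int_{X'}h(\eta(lw_k\bmod1))\,d\mu\to\mu(X')\int h\,d\mu\quad\text{as }l\to\infty,\qquad h\in C(X).
$$
For $f\in C(X)$, approximate the bounded Borel map $y\mapsto f\circ T_{\beta_k(y)}\in C(X)$ in the mean by simple maps. Since $T$ preserves $\mu$, we obtain $\int f\circ\pi_{k,l}\,d\mu\to\int f\,d\mu$ as $l\to\infty$. So we can choose $l(k)$ such that the distributions of $\pi_k:=\pi_{k,l(k)}$ converge weakly to $\mu$.

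There are $\theta_k\in\Aut(X,\mu)$ with $d(\theta_k,\pi_k)\to0$ in measure. Indeed, partition $X$ into finitely many sets of small diameter with null boundaries. For large $k$, their $\pi_k$-preimages have almost the same measures as the sets themselves. Correct the preimages on a small set and map them isomorphically onto these sets.

By construction, $\mu\{\pi_kS_\gamma=T_\gamma\pi_k\}\to1$ uniformly on each compact $Q\subset\Gamma$. For $f\in C(X)$ the family $\{f\circ T_\gamma\mid\gamma\in Q\}$ is equicontinuous. Hence
$$
\sup_{\gamma\in Q}\|f\circ\theta_k\circ S_\gamma-f\circ T_\gamma\circ\theta_k\|\to0.
$$
Thus $\theta_k(S,1)\to(T,1)$, and $(T,1)\in\mc C$.

If $(T,\phi)$ is free, then \eqref{Cob} shows that it is a limit of pairs equivalent to $(T,1)$. So $\mc C$ contains all free pairs. Finally, let $P=(T,\phi)$ be arbitrary. The pair $P':=(T\times S,\phi\otimes1)$ is free, and $\Delta(P',\kappa)=0$ for the first coordinate projection $\kappa$ and all $Q,F$. By Lemma~\ref{Iso}, $P\in\mc C$.
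\end{proof}

\section{Weakly mixing actions with prescribed multiplicities}\label{WMSec}

In this section we prove Theorem~\ref{MainTh}(i). We begin with some standard spectral facts.

Let $V$ be a unitary representation of a locally compact second countable Abelian group $K$ in a separable Hilbert space. Denote by $\mc Z_V(h)$ the cyclic subspace of a vector $h$. We write $V\perp V'$ if the maximal spectral types of $V$ and $V'$ are mutually singular. In that case
\begin{equation}\label{Sum}
\mc Z_{V\oplus V'}(h\oplus h')=\mc Z_V(h)\oplus\mc Z_{V'}(h')\quad\text{for all }h,h'.
\end{equation}
The words ``mixing'' and ``rigid'' are applied to representations in the same sense as to $U_T$. For a finite set $F$ of vectors, let
$$
\cyc(V,F):=\inf_h\max_{f\in F}\dist(f,\mc Z_V(h)).
$$
This quantity is $1$-Lipschitz in the vectors of $F$. An inequality $\cyc(V,F)<\varepsilon$ is witnessed by one vector $h$ and finitely many linear combinations of its translates. It is therefore an open condition on $V$ in the topology of pointwise strong convergence.

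\begin{Lem}\label{Gdelta}
The representation $V$ has simple spectrum if and only if $\cyc(V,F)=0$ for all finite subsets $F$ of a fixed orthonormal basis. Each of the following is a $G_\delta$ condition: $V$ has simple spectrum; $V$ has continuous spectrum; $V$ is rigid; $V\perp V'$.
\end{Lem}

\begin{proof}
The first statement is the Katok--Stepin criterion (cf.\ \cite[Lemmata~1.2, 1.3]{DS}). Necessity is clear. Conversely, the condition extends to all finite sets $F$ by linearity and density. If the spectrum is not simple, there are unit vectors $f_1,f_2$ which are orthogonal and of equal length in almost every fiber of the spectral decomposition. The fibers of a cyclic subspace $\mc Z$ have dimension at most one. Hence $\dist(f_1,\mc Z)^2+\dist(f_2,\mc Z)^2\ge1$, and $\cyc(V,\{f_1,f_2\})>0$.

By Wiener's lemma, the spectrum is continuous if and only if $0$ lies in the weak closure of $V(K)$. Rigidity means that $I$ lies in the strong closure of $V(K\setminus Q)$ for each $Q$ from an exhausting sequence of compact sets. Finally, $V\perp V'$ if and only if $f\oplus0\in\mc Z_{V\oplus V'}(f\oplus f')$ for all basis vectors $f,f'$. Each of these conditions is a countable intersection of open ones.
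\end{proof}

Let $P=(T,\phi)$ be a pair on $X$. For $m\in M$ and $b\colon X\to D$, put
$$
b^m:=\prod_{j\in J}(b\circ T_j)^{m(j)}.
$$
Since $J$ commutes with $G$, the functions $\phi_g^m:=(\phi_g)^m$ form a cocycle. So we have unitary representations of $G$ in $L^2(X)$ given by
$$
U^m_P(g)f:=\phi_g^m\cdot f\circ T_g.
$$
We have $\phi_g^{jm}=\phi^m_g\circ T_j$. Therefore the operator $U_T(j)\colon f\mapsto f\circ T_j$ of $L^2(X)$ intertwines $U^m_P$ with $U_P^{jm}$, and
\begin{equation}\label{Equiv}
U_P^{jm}\cong U_P^m\quad\text{for all }j\in J.
\end{equation}

Fix a set $\mc R\subset M$ which meets each $J$-orbit exactly once. In particular, $0\in\mc R$. Let $\mc H_0:=L_0^2(X)$ and $\mc H_m:=L^2(X)$ for $m\ne0$. Let $V_P^0$ be the Koopman representation of $\Lambda$ in $\mc H_0$. For $m\ne0$, let $V^m_P$ be the extension of $U^m_P$ to $\Lambda$ in which $a$ acts trivially. Our main object is the representation
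$$
V_P:=\bigoplus_{m\in\mc R}V_P^m\quad\text{of $\Lambda$ in}\quad\mc H(X):=\bigoplus_{m\in\mc R}\mc H_m.
$$
The maps $(P,g)\mapsto U_P^m(g)$ and $(P,\lambda)\mapsto V_P(\lambda)$ are jointly strongly continuous. Replacing $\phi$ by $\phi\,\partial b$ replaces $U_P^m(g)$ by
\begin{equation}\label{Conj}
f\mapsto (b^m)^{-1}\,U^m_P(g)(b^mf).
\end{equation}
Hence equivalent pairs have unitarily equivalent representations $U^m_P$, $V_P^m$ and $V_P$.

Call $P$ \emph{admissible} if $T\rs G$ is faithful and $T\rs B_i$ is ergodic for $0<i<N$. The admissible pairs form a $G_\delta$ subset $\mc P_{\rm ad}\subset\mc P$. Indeed, ergodicity is a $G_\delta$ condition by the mean ergodic theorem. Also, for each compact $Q\subset G\setminus\{0\}$, the condition that $T_g\ne\id$ for all $g\in Q$ is open.

Given a subgroup $H\subset M$, let $\phi^H_g(x)\in\widehat H$ be the character $m\mapsto\phi_g^m(x)$. Equip the compact group $\widehat H$ with Haar measure and define a $G$-action on $X\times\widehat H$ by
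$$
T^H_g(x,\chi):=(T_gx,\chi\,\phi_g^H(x)).
$$

\begin{Lem}\label{Mult}
Suppose that $P$ is admissible and $V_P$ has simple continuous spectrum. Then $T^H$ is free and weakly mixing, and
$$
\mc M(T^H)=\{N\}\cup\{\ell_H(m)\mid0\ne m\in H\}.
$$
If $V_P\rs G$ is rigid or mixing, then so is $T^H$.
\end{Lem}

\begin{proof}
We first treat the base, following the idea of \cite[Lemma~1.6]{DS}. Let $\Pi$ be the projection valued measure on $\widehat B$ of the Koopman representation of $B$ in $\mc H_0$. The characters fixed by the dual of $A^i$ form the annihilator of $B_i$. For $0<i<N$ this set is $\Pi$-null, because $T\rs B_i$ is ergodic. So $\Pi$ is carried by the characters whose $A$-orbits have length $N$. Choose a Borel set $\Omega$ which meets each such orbit exactly once, and put $\mc K:=\Pi(\Omega)\mc H_0$. Then
$$
\mc H_0=\bigoplus_{i=0}^{N-1}V_P^0(a^i)\mc K.
$$
Since $G$ is central, $\mc K$ is $G$-invariant. Let $W$ be the representation of $G$ in $\mc K$. Then $V^0_P\rs G$ is the sum of $N$ copies of $W$, and the representation of $G$ on the $a$-invariant vectors of $\mc H_0$ is equivalent to $W$.

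The representation of $G$ on the $a$-invariant vectors of $\mc H(X)$ is thus equivalent to
$$
W\oplus\bigoplus_{0\ne m\in\mc R}U^m_P.
$$
It has simple spectrum, because $V_P$ does. So its summands have simple and pairwise singular spectra. On the other hand, Fourier expansion over $\widehat H$ and \eqref{Equiv} give
$$
U_{T^H}\cong (V^0_P\rs G)\oplus\bigoplus_{0\ne m\in H}U_P^m\cong N\cdot W\oplus\bigoplus_{0\ne m\in\mc R}\ell_H(m)\cdot U_P^m.
$$
This yields the formula for $\mc M(T^H)$. It also shows that $U_{T^H}$ inherits continuity of the spectrum, rigidity and mixing from $V_P\rs G$. Finally, $T^H$ is faithful and ergodic, hence free.
\end{proof}

To verify the hypotheses of Lemma~\ref{Mult} generically, we need two kinds of examples. Call a pair $P$ \emph{mixing} if $V_P\rs G$ is mixing.

\begin{Lem}\label{MixEx}
There is a free mixing pair $(S,\psi)$ such that $S\rs B$ is mixing. In particular, this pair is admissible.
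\end{Lem}

\begin{proof}
The Gaussian action of $G\times D$ associated with the regular representation is mixing and faithful, hence free. Since $D$ is compact, we can write its space as a product $Y_0\times D$, where $D$ acts by multiplication and $G$ acts by
$$
(y,z)\mapsto(S^0_gy,\psi^0_g(y)z).
$$
The $G$-action $S^0$ is free and mixing. For $0\ne c\in C$, the functions $f(y)z^c$ have zero mean. Therefore the representation $f\mapsto(\psi_g^0)^c\cdot f\circ S^0_g$ is mixing on the whole of $L^2(Y_0)$.

Write $\Gamma=G\times\Gamma'$, where $\Gamma':=J\times(B\rtimes\langle a\rangle)$ is countable. On $Y_0^{\Gamma'}$ with the product measure, put
$$
(S_{(g,\gamma)}y)(\gamma'):=S_g^0(y(\gamma'\gamma)),\qquad\psi_g(y):=\psi^0_g(y(1)).
$$
Almost surely, the coordinates of $y$ have trivial stabilizers and lie in pairwise different $S^0$-orbits. So $S$ is free. The action $S\rs B$ is Bernoulli, and $S\rs G$ is a product of mixing actions. Finally, $\psi^m_g(y)=\prod_j\psi_g^0(y(j))^{m(j)}$. If $m(j)\ne0$, then the coordinate $y(j)$ splits off a mixing tensor factor of $U^m_{(S,\psi)}$. Hence this representation is mixing for every $m\ne0$.
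\end{proof}

For $m\ne0$, let $J_m:=\{j\in J\mid jm=m\}$. This group is trivial if $C=\Z$, but need not be trivial otherwise. The formula
$$
\widetilde U^m_P(g,j):=U^m_P(g)U_T(j)
$$
defines a representation of $G\times J_m$.

Part (i) of the next lemma is a variant of \cite[Lemma~1.4]{DS} which is valid for all $G$. Part (ii) is the key to the proof: it removes the multiplicity $N$ from the non-trivial Fourier components.

\begin{Lem}\label{PointEx}
\begin{enumerate}
\item[(i)] There is a free pair $P=(T,1)$ such that $V_P$ has pure point spectrum, $V_P\rs G$ is rigid, $V_P^0$ has simple spectrum, and $U_T(j)$ lies in the strong closure of $U_P^m(G)$ for all $j\in J$ and $m\in M$.
\item[(ii)] Given $0\ne m\in M$ and $m'\in M\setminus Jm$, there is a free pair $P'$ such that $\widetilde U_{P'}^m$ has simple spectrum and $U^m_{P'}\perp U^{m'}_{P'}$.
\end{enumerate}
\end{Lem}

\begin{proof}
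(i) Let $\Sigma_0$ be a countable dense subgroup of $\widehat G$. By Lemma~\ref{Ring}, there is a subgroup $\Sigma_1\cong C^{(\N)}$ of $\widehat G$ which meets $\Sigma_0$ trivially. Regard $\Sigma:=\Sigma_0\Sigma_1$ as a discrete group, and let $Z:=\widehat\Sigma=\widehat\Sigma_0\times\widehat\Sigma_1$. The natural homomorphism $r\colon G\to Z$ has dense range, and its first coordinate is one-to-one. The group $\widehat\Sigma_1\cong D^\N$ contains a copy of $J\times B$. Using this copy, we extend $r$ to a one-to-one continuous homomorphism
$$
r\colon G\times J\times B\to Z.
$$
Let $A$ act trivially on $G\times J$. On $Z\times\ZZ N$ with Haar measure, put
$$
T_\gamma(z,i):=(r(A^{-i}\gamma)z,i)\quad(\gamma\in G\times J\times B),\qquad T_a(z,i):=(z,i+1).
$$
Since $T_aT_\gamma T_a^{-1}=T_{A\gamma}$, this defines a $\Gamma$-action. It is free because $r$ is one-to-one.

The group $\Lambda$ acts by a dense subgroup of translations of $Z\times\ZZ N$. So $V_P^0$ has simple pure point spectrum. The cocycle is trivial, so each $U_P^m$ is given by the translations by $r(g)$. It has pure point spectrum, and it is rigid because $Z$ is compact and $G$ is not. Finally, $T_j$ is the translation by $r(j)\in\overline{r(G)}$.

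(ii) Let $F:=\supp m\cup\supp m'$. Choose a homomorphism $q$ of $J$ onto a finite group $\bar J$ which is one-to-one on $FF^{-1}F$. Denote the images of $m,m'$ in $C[\bar J]$ by $\bar m,\bar m'$. Then $\bar m\ne0$ and, for all $d\in\bar J$,
\begin{equation}\label{Quot}
d\bar m\ne\bar m',\qquad d\bar m=\bar m\iff d\in q(J_m).
\end{equation}
Indeed, suppose that $d\bar m$ is the image of $m''\in\{m,m'\}$. Comparing supports, we see that $d=q(j)$ for some $j\in FF^{-1}$. The element $jm-m''$ is supported in $FF^{-1}F$ and has zero image. Hence $jm=m''$, and \eqref{Quot} follows.

By Lemma~\ref{Ring}, there are characters $\omega_{i,d}\in\widehat G$, $(i,d)\in\ZZ N\times\bar J$, which form a basis of a free $C$-module meeting $\Sigma$ trivially. They take values in $D$. Let $T'$ be the $\Gamma$-action on $Z\times\ZZ N\times\bar J$ which is the product of $T$ with the translation action on $\bar J$ through $\Gamma\to J\to\bar J$. It is free. The group $G$ does not move the last two coordinates, so
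$$
\phi_g(z,i,d):=\omega_{i,d}(g)
$$
is a cocycle of $T'\rs G$. Put $P':=(T',\phi)$.

For $v\in C[\bar J]$, let $\alpha_i(v):=\prod_d\omega_{i,d}^{v(d)}$. Then $\phi_g^m(z,i,d)=\alpha_i(d\bar m)(g)$. The functions
$$
e_{\sigma,i,d}:=\sigma\otimes1_{\{(i,d)\}},\qquad\sigma\in\Sigma=\widehat Z,
$$
form an orthogonal basis of eigenvectors of $U^m_{P'}$, with eigenvalues $\sigma\,\alpha_i(d\bar m)\in\widehat G$. The same is true for $m'$. By the choice of the $\omega_{i,d}$, an equality $\sigma\alpha_i(v)=\sigma'\alpha_{i'}(v')$ with $v\ne0$ forces $\sigma=\sigma'$, $i=i'$ and $v=v'$.

It now follows from \eqref{Quot} that $U_{P'}^m$ and $U_{P'}^{m'}$ have no common eigenvalue. It also follows that each eigenspace of $U^m_{P'}$ is spanned by the $e_{\sigma,i,d}$ with $\sigma,i$ fixed and $d$ in one coset of $q(J_m)$. The operators $U_{T'}(j)$, $j\in J_m$, permute these vectors transitively up to scalars. So each eigenspace is cyclic for $\widetilde U_{P'}^m$. Different eigenspaces are spectrally disjoint, and hence $\widetilde U^m_{P'}$ has simple spectrum.
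\end{proof}

We can now prove the main result of this section.

\begin{Th}\label{Generic}
A generic $P\in\mc P$ is admissible, $V_P$ has simple continuous spectrum, and $V_P\rs G$ is rigid. Moreover, if $W$ is a fixed representation of $\Lambda$ with continuous spectrum, then $V_P\perp W$ for a generic $P$.
\end{Th}

\begin{proof}
Consider the following countable list of conditions on $P=(T,\phi)$, in which $m$ runs over $M\setminus\{0\}$:
\begin{enumerate}
\item[(a)] $P$ is admissible, and $V_P\rs G$ has continuous spectrum;
\item[(b)] $V_P^0$ has simple spectrum, $V_P\rs G$ is rigid, and $V_P\perp W$;
\item[(c)] $U_T(j)$ lies in the strong closure of $U^m_P(G)$, for given $m$ and $j\in J_m$;
\item[(d)] $\widetilde U^m_P$ has simple spectrum and $U_P^m\perp U_P^{m'}$, for given $m$ and $m'\notin Jm$.
\end{enumerate}
Each of them defines a $G_\delta$ set. This is clear for (c), and for the others it follows from Lemma~\ref{Gdelta}. Each is invariant under equivalence of pairs. For (c) and (d) this follows from \eqref{Conj}, because $b^m\circ T_j=b^{jm}=b^m$ when $j\in J_m$. Each holds for some free pair, by Lemmata~\ref{MixEx} and~\ref{PointEx}. By Lemma~\ref{Dense}, a generic $P$ satisfies all of them.

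For such $P$, condition (c) shows that $U^m_P$ and $\widetilde U_P^m$ have the same cyclic subspaces. So $U^m_P$ has simple spectrum by (d). Together with (b), this shows that all $V^m_P$, $m\in\mc R$, have simple spectrum. They are pairwise spectrally disjoint, because their restrictions to $G$ are so by (d). Hence $V_P$ has simple spectrum. The remaining assertions follow from (a) and (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainTh}(i)]
If $E\ne\{\infty\}$, let $N:=\min E$. Take $H$ from Lemma~\ref{Alg} and $P$ from Theorem~\ref{Generic}. By Lemma~\ref{Mult}, the action $T^H$ is free, rigid and weakly mixing, and $\mc M(T^H)=\{N\}\cup E=E$.

For $E=\{\infty\}$, take the countably infinite Cartesian power of any action $T$ just constructed. It is again free, rigid and weakly mixing. Its Koopman representation is the sum of the tensor powers $U_T^{\otimes n}$, $n\in\N$, each taken infinitely many times.
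\end{proof}

\section{Mixing actions with prescribed multiplicities}\label{MixSec}

In this section we prove Theorem~\ref{MainTh}(ii). In view of Lemma~\ref{Mult}, we have to find an admissible mixing pair $P$ such that $V_P$ has simple spectrum.

Fix an orthonormal basis $\mc B$ of $\mc H(X)$ which is a union of bases of the summands $\mc H_m$. Let $\mc P_{\rm mix}\subset\mc P$ be the set of admissible mixing pairs. It is non-empty by Lemma~\ref{MixEx}. The map
$$
P\mapsto\bigl(P,\ (g\mapsto\langle V_P(g)f,f'\rangle)_{f,f'\in\mc B}\bigr)
$$
identifies $\mc P_{\rm mix}$ with a closed subset of $\mc P_{\rm ad}\times C_0(G)^{\mc B\times\mc B}$, where $C_0(G)$ has the supremum norm. We give $\mc P_{\rm mix}$ the resulting Polish topology. It is finer than the topology induced from $\mc P$.

\begin{Lem}\label{MixDense}
For each finite $F\subset\mc B$ and each $\varepsilon>0$, the open set
$$
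\{P\in\mc P_{\rm mix}\mid\cyc(V_P,F)<\varepsilon\}
$$
is dense in $\mc P_{\rm mix}$.
\end{Lem}

\begin{proof}
Fix $P=(T,\phi)\in\mc P_{\rm mix}$ and a neighborhood $\mc U$ of $P$ in $\mc P$. For $P'\in\mc P$ and $g\in G$, let $\mathsf c(P',g)$ be the matrix $(\langle V_{P'}(g)f,f'\rangle)_{f,f'\in F}$. We denote by $|\cdot|$ the maximum of the moduli of the entries of a matrix. We are free to enlarge $F$ and to decrease $\varepsilon$. So it suffices to find $P'\in\mc U\cap\mc P_{\rm mix}$ with
\begin{equation}\label{Goal}
\cyc(V_{P'},F)<\varepsilon,\qquad\sup_{g\in G}|\mathsf c(P',g)-\mathsf c(P,g)|\le5\varepsilon.
\end{equation}
Choose a compact $Q_0\subset G$ such that $|\mathsf c(P,g)|<\varepsilon$ for $g\notin Q_0$. After shrinking $\mc U$, we may assume that $\mc U=\{P'\mid\Delta(P',\id)<\delta\}$ for some $\Delta$ of the form \eqref{Delta}, and that $|\mathsf c(P',g)-\mathsf c(P,g)|<\varepsilon$ for all $P'\in\mc U$ and $g\in Q_0$. The second inequality in \eqref{Goal} will then follow from
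\begin{equation}\label{Goal2}
\sup_{g\notin Q_0}|\mathsf c(P',g)|<4\varepsilon.
\end{equation}

Fix an integer $n>1/\varepsilon$, and realize the pair $(S,\psi)$ of Lemma~\ref{MixEx} on $X$. We shall choose $n$ mixing pairs whose large correlations outside $Q_0$ occur at disjoint sets of times. We then combine them into one mixing pair that averages their correlations.

\emph{Step 1: choice of $n$ pairs.} Let $F^{(i)}:=\{f\oplus\dots\oplus f\mid f\in F\}\subset\mc H(X)^{i}$. We construct pairs $P_i=(T^i,\phi^i)\in\mc U$ equivalent to $(S,\psi)$ and compact sets $Q_0\subset Q_1\subset\dots\subset Q_n\subset G$ such that, for $1\le i\le n$,
\begin{align}
&\cyc(V_{P_1}\oplus\dots\oplus V_{P_i},F^{(i)})<\varepsilon,\label{S1}\\
&|\mathsf c(P_i,g)-\mathsf c(P,g)|<\varepsilon\quad\text{for }g\in Q_{i-1},\label{S2}\\
&|\mathsf c(P_i,g)|<\varepsilon\quad\text{for }g\notin Q_i.\label{S3}
\end{align}
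Suppose this has been done for the indices less than $i$. The pairs in $\mc U$ that satisfy \eqref{S2} form an open subset of $\mc P$ containing $P$. The representation $W:=\bigoplus_{l<i}V_{P_l}$ has continuous spectrum. By Theorem~\ref{Generic}, this open set contains a pair $P^*$ such that $V_{P^*}$ has simple spectrum and $V_{P^*}\perp W$. By \eqref{Sum} and the induction hypothesis, \eqref{S1} holds with $P^*$ in place of $P_i$.

Condition \eqref{S1} is open in $P_i$. So Lemma~\ref{Dense} gives a pair $P_i\in\mc U$ which is equivalent to $(S,\psi)$ and satisfies \eqref{S1} and \eqref{S2}. This pair is mixing, which allows us to choose $Q_i$.

If $g\notin Q_0$, then $|\mathsf c(P_i,g)|<2\varepsilon$ unless $g\in Q_i\setminus Q_{i-1}$. The latter happens for at most one $i$. Hence
\begin{equation}\label{Average}
\frac1n\sum_{i=1}^n|\mathsf c(P_i,g)|\le3\varepsilon\quad\text{for all }g\notin Q_0.
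\end{equation}

\emph{Step 2: combining the pairs.} On $Y:=X^{n+1}$, with points $y=(x_0,\dots,x_n)$, consider the pair $(R,\Phi)$ given by
$$
R:=S\times T^1\times\dots\times T^n,\qquad\Phi_g(y):=\prod_{i=1}^n\phi^i_g(x_i).
$$
For each $m\in M$ we have, on $L^2(Y)$,
\begin{equation}\label{Tensor}
U^m_{(R,\Phi)}=U^0_{(S,\psi)}\otimes U^m_{P_1}\otimes\dots\otimes U^m_{P_n}.
\end{equation}
For $m\ne0$ this product has a mixing factor. The actions $R\rs G$ and $R\rs B$ are products of mixing actions, and $R$ is free. So $(R,\Phi)$ is mixing and admissible.

By Lemma~\ref{Rokhlin}, there are uniformly distributed maps $\iota_k\colon X\to\{1,\dots,n\}$ such that
\begin{equation}\label{Slow}
\mu\{\iota_k\circ S_\gamma\ne\iota_k\}\to0\quad\text{uniformly on compact subsets of }\Gamma.
\end{equation}
By \eqref{Cob}, there are $b_{i,k}\colon X\to D$ such that
\begin{equation}\label{Cob2}
\|\phi^i_g\cdot b_{i,k}\circ T^i_g/b_{i,k}-1\|\to0\quad\text{uniformly on compact subsets of }G.
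\end{equation}
We abbreviate $\iota_k(x_0)$ to $\iota$ and define
$$
\kappa_k(y):=x_\iota,\qquad b_k(y):=\prod_{1\le l\le n,\ l\ne\iota}b_{l,k}(x_l),\qquad P^{(k)}:=(R,\Phi\,\partial b_k).
$$
The map $\kappa_k\colon Y\to X$ preserves measure. The pair $P^{(k)}$ is equivalent to $(R,\Phi)$, so it is mixing and admissible.

On the set where $\iota_k(S_gx_0)=\iota_k(x_0)$, the function $(\Phi\,\partial b_k)_g$ is the product of $\phi^\iota_g(x_\iota)$ and $n-1$ factors of the kind estimated in \eqref{Cob2}. Therefore
\begin{equation}\label{Near}
\|(\Phi\,\partial b_k)_g-\phi_g^\iota(x_\iota)\|\to0\quad\text{uniformly on compact subsets of }G.
\end{equation}
Also, $\kappa_k(R_\gamma y)=T^\iota_\gamma x_\iota$ whenever $\iota_k(S_\gamma x_0)=\iota_k(x_0)$. The exceptional set depends only on $x_0$, and its measure is small by \eqref{Slow}. Integrating first over $x_1,\dots,x_n$, we obtain
\begin{equation}\label{Lim1}
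\limsup_{k\to\infty}\Delta(P^{(k)},\kappa_k)\le\max_{1\le i\le n}\Delta(P_i,\id)<\delta.
\end{equation}

\emph{Step 3: approximate cyclicity.} Define an isometry $I_k\colon\mc H(X)^n\to\mc H(Y)$, separately for each $m\in\mc R$, by
$$
I_k(f_1\oplus\dots\oplus f_n)(y):=\sqrt n\,f_\iota(x_\iota).
$$
Compose \eqref{Near} with $R_j$ for $j\in\supp m$, and use \eqref{Slow} for these $j$. This gives
$$
\|(\Phi\,\partial b_k)_g^m-(\phi^\iota_g)^m(x_\iota)\|\to0\quad\text{for all }m\in M,\ g\in G,
$$
where $(\phi_g^i)^m$ is formed with the action $T^i$. Together with \eqref{Slow} and dominated convergence, it follows that
$$
\|V_{P^{(k)}}(\lambda)I_kh-I_k(V_{P_1}\oplus\dots\oplus V_{P_n})(\lambda)h\|\to0
$$
for all $\lambda\in\Lambda$ and $h\in\mc H(X)^n$. Apply this to a vector $h$ and the finitely many $\lambda$ that witness \eqref{S1} for $i=n$. Since $I_k(f\oplus\dots\oplus f)=\sqrt n\,f\circ\kappa_k$, we get
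\begin{equation}\label{Lim2}
\limsup_{k\to\infty}\cyc(V_{P^{(k)}},F\circ\kappa_k)<\varepsilon/\sqrt n\le\varepsilon.
\end{equation}

\emph{Step 4: correlations, uniformly in $g$.} We claim that for all $f,f'\in F$,
\begin{equation}\label{Lim3}
\limsup_{k\to\infty}\ \sup_{g\notin Q_0}|\langle V_{P^{(k)}}(g)(f\circ\kappa_k),f'\circ\kappa_k\rangle|\le3\varepsilon.
\end{equation}
We may assume that $f$ and $f'$ lie in the same $\mc H_m$, since otherwise the inner product vanishes. By \eqref{Conj}, the inner product is equal to
$$
\langle U^m_{(R,\Phi)}(g)(b_k^m\cdot f\circ\kappa_k),\,b_k^m\cdot f'\circ\kappa_k\rangle.
$$
Let $u_{i,k}:=b_{i,k}^m$, formed with the action $T^i$, and put
$$
f_{i,k}(y):=1_{\{\iota_k=i\}}(x_0)\,f(x_i)\prod_{1\le l\le n,\ l\ne i}u_{l,k}(x_l).
$$
Define $f'_{i,k}$ in the same way. The functions $b_k^m\cdot f\circ\kappa_k$ and $\sum_if_{i,k}$ have the same modulus. They agree whenever $\iota_k(S_jx_0)=\iota_k(x_0)$ for all $j\in\supp m$. By \eqref{Slow}, their difference tends to $0$ in norm. So it is enough to estimate
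\begin{equation}\label{Double}
\sum_{i,i'=1}^n\langle U^m_{(R,\Phi)}(g)f_{i,k},f'_{i',k}\rangle.
\end{equation}
By \eqref{Tensor}, each term is a product of $n+1$ inner products of modulus at most $1$. The one that corresponds to $x_0$ is at most $1/n$. Hence a term with $i=i'$ is bounded by $\frac1n|\mathsf c(P_i,g)|$. For $g\notin Q_0$, these terms contribute at most $3\varepsilon$ by \eqref{Average}.

A term with $i\ne i'$ is bounded by $|\langle U_{P_i}^m(g)f,u_{i,k}\rangle|$. We show that this tends to $0$ uniformly in $g\in G$. By \eqref{Cob2}, the unit vectors $u_{i,k}$ satisfy $\|U^m_{P_i}(h)u_{i,k}-u_{i,k}\|\to0$ for each $h\in G$. Since $G$ is Abelian, for $v\in\mc H_m$ and $h\in G$ we have
$$
\sup_{g\in G}|\langle U^m_{P_i}(g)(U_{P_i}^m(h)v-v),u_{i,k}\rangle|\le\|v\|\,\|U^m_{P_i}(-h)u_{i,k}-u_{i,k}\|\to0.
$$
The pair $P_i$ is mixing, so $U^m_{P_i}$ has no non-zero invariant vector in $\mc H_m$. Therefore the vectors $U^m_{P_i}(h)v-v$ span a dense subspace of $\mc H_m$, and the uniform convergence extends to $f$. Thus the terms of \eqref{Double} with $i\ne i'$ tend to $0$ uniformly, and \eqref{Lim3} is proved.

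\emph{Step 5: return to $X$.} Using \eqref{Lim1}, \eqref{Lim2} and \eqref{Lim3}, fix $k$ such that the three quantities estimated there are less than $\delta$, $\varepsilon$ and $4\varepsilon$, respectively. Apply Lemma~\ref{Iso} to $\kappa_k$ and put $P'_l:=\theta_lP^{(k)}\in\mc P_{\rm mix}$. Then $P'_l\in\mc U$ for large $l$. Moreover,
\begin{align*}
\cyc(V_{P'_l},F)&=\cyc(V_{P^{(k)}},F\circ\theta_l),\\
\langle V_{P'_l}(g)f,f'\rangle&=\langle V_{P^{(k)}}(g)(f\circ\theta_l),f'\circ\theta_l\rangle,
\end{align*}
and $f\circ\theta_l\to f\circ\kappa_k$ in norm for each $f\in F$. Hence, for large $l$, the pair $P':=P'_l$ satisfies $\cyc(V_{P'},F)<\varepsilon$ and \eqref{Goal2}. This proves \eqref{Goal}.
\end{proof}

Lemmata~\ref{MixDense} and~\ref{Gdelta}, together with the Baire category theorem, give the main result of this section.

\begin{Th}\label{GenericMix}
For a generic $P\in\mc P_{\rm mix}$, the representation $V_P$ has simple spectrum.
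\end{Th}

\begin{proof}[Proof of Theorem~\ref{MainTh}(ii)]
If $E\ne\{\infty\}$, let $N:=\min E$. Take $H$ from Lemma~\ref{Alg} and $P$ from Theorem~\ref{GenericMix}. The spectrum of $V_P$ is continuous because $P$ is mixing. By Lemma~\ref{Mult}, the action $T^H$ is free and mixing, and $\mc M(T^H)=E$. As in part (i), the countably infinite Cartesian power of any such action realizes $\{\infty\}$, and it is free and mixing.
\end{proof}

\end{document}
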